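# Squarefree Gröbner degenerations of smooth varieties in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Constantinescu, De Negri and Varbaro conjectured that if the ideal of a nonsingular projective variety has a squarefree initial ideal, then its coordinate ring is Cohen–Macaulay with negative $a$-invariant. Ramkumar recently proved this in characteristic zero by Hodge theory. We prove it over every field, and deduce that in positive characteristic the coordinate ring is $F$-rational. We also obtain restrictions that are new in characteristic zero. For a normal variety the initial complex is simply connected, and over an algebraically closed field the variety has no nontrivial finite torsors. For a nonsingular surface the initial complex is collapsible. The main proof compares the special fibre with a tropical variety, using a derived form of Hironaka's normality argument.

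## 1. Introduction

Let $k$ be a field and $S=k[x_1,\dots,x_n]$, graded by positive integers $d_i=\deg x_i$. The grading is *standard* if all $d_i=1$. Throughout, $I\subset S$ is a homogeneous prime ideal with $\dim S/I\ge1$ whose initial ideal for some term order $<$ is squarefree. Thus $S/\mathrm{in}_<(I)=k[\Delta]$ is the Stanley–Reisner ring of a simplicial complex $\Delta$. Put
$$R=S/I,\qquad \mathfrak m=(x_1,\dots,x_n),\qquad X=\operatorname{Proj}R,\qquad U=\operatorname{Spec}R\setminus\{\mathfrak m\}.$$

The following was asked by Conca and Varbaro [CV, Question 3.17] and conjectured, over an arbitrary field, in [CDV, Conjecture 2].

**Conjecture.** *If the grading is standard and $X$ is nonsingular, then $k[\Delta]$ is Cohen–Macaulay with negative $a$-invariant.*

### Previous results

- Constantinescu, De Negri and Varbaro [CDV] proved the conjecture for degree reverse lexicographic orders and for some special classes of complexes.
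- Huang, Tarasova, Varbaro and Witt [HTVW] proved it for smooth curves over any field, by showing that $\Delta$ is a tree.
- Ramkumar [Ra, Theorems 1.6 and 1.7] proved it in characteristic zero, more generally when $X$ has rational singularities. His proof uses mixed Hodge structures.

To my knowledge, the conjecture was open in positive characteristic in every dimension $\dim X\ge2$.

### New results

**Theorem A.** *The conjecture holds over every field. If the grading is standard and $X$ is nonsingular, then $R$ and $k[\Delta]$ are Cohen–Macaulay with negative $a$-invariant, and $H^j(X,\mathcal O_X)=0$ for all $j>0$. If $\operatorname{char}k>0$, then $R$ is $F$-rational.*

We prove a more precise statement. A variable lying in $\mathrm{in}_<(I)$ can be eliminated using the reduced Gröbner basis, without changing $R$ or $k[\Delta]$. So we assume that every $i\in[n]=\{1,\dots,n\}$ is a vertex of $\Delta$. Number the variables so that $x_i^{d_j}<x_j^{d_i}$ for $i<j$. For the standard grading this means $x_1<\dots<x_n$. Let $\Delta_m$ be the subcomplex induced on $[m]$, so that $\Delta_n=\Delta$.

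**Theorem B.** *Let the field and the positive grading be arbitrary.*

1. *If $U$ is normal, then every $\Delta_m$, $1\le m\le n$, is connected and simply connected.*
2. *If $U$ is pseudo-rational, then every $\Delta_m$ is acyclic over $k$, and $R$ and $k[\Delta]$ are Cohen–Macaulay with negative $a$-invariant.*
3. *If $\operatorname{char}k>0$ and $U$ is $F$-rational, then $R$ is $F$-rational.*

Pseudo-rational varieties include regular varieties, $F$-rational varieties, and varieties with rational singularities in characteristic zero. The next corollary extends the theorem of [HTVW] on trees to surfaces.

**Corollary C.** *If $U$ is pseudo-rational and $\dim X\le2$, then $\Delta$ is collapsible.*

The last result constrains $X$ itself.

**Theorem D.** *Let $k$ be algebraically closed, the grading standard, and $X$ normal. Then every torsor over $X$ under a finite $k$-group scheme is trivial. In particular $\pi_1^{\text{ét}}(X)=1$ and $\operatorname{Pic}X$ is torsion-free.*

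For example, no Enriques surface and no fake projective plane has a squarefree initial ideal, in any embedding and any coordinates. Over $\mathbb C$ these surfaces have $H^1(\mathcal O)=H^2(\mathcal O)=0$, so the conjecture does not exclude them.

As far as I know, Theorem B(1), the acyclicity of $\Delta_m$ for $m<n$, Corollary C and Theorem D are new in characteristic zero too.

### Method

The normality step in Theorem B(1) draws on Cartwright's paper [Ca]. He relates initial degenerations to the underlying tropical variety through Hironaka's argument [Hi], in which conditions on the special fibre force the total space of the degeneration to be normal.

We modify the total space of the Gröbner degeneration so that its special fibre is stratified by the cells of a tropical variety. The valuation on $k$ is trivial, so this tropical variety is a cone, and hence contractible. Normality of the total space transfers simple connectivity to $\Delta$. A derived version of normality, proved with Frobenius, transfers acyclicity. No resolution of singularities is needed in positive characteristic.

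The modification follows Tevelev [Te]. Comparisons between such strata and tropical topology appear in work of Hacking [Hac] and Helm–Katz [HK].

## 2. Preliminaries

A *variety* is an integral separated $k$-scheme of finite type. A variety $Z$ is *pseudo-rational* if it is normal and Cohen–Macaulay and the trace $f_*\omega_Y\to\omega_Z$ is surjective for every proper birational $f:Y\to Z$ with $Y$ a normal variety.

We use the following known results.

**(K1)** For all $i,j$ we have $\dim_kH^i_{\mathfrak m}(R)_j=\dim_kH^i_{\mathfrak m}(k[\Delta])_j$. This is the main theorem of [CV]. It holds for every positive grading; see [CDV, §2].

**(K2)** The $\mathbb Z^n$-graded module $H^i_{\mathfrak m}(k[\Delta])$ lives in multidegrees $a\le0$. The dimension of its part of such a degree depends only on the support of $a$. Its part of degree $0$ is $\widetilde H^{i-1}(\Delta;k)$. This is Hochster's formula [BH, Theorem 5.3.8].

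**(K3)** Regular varieties [LT] and $F$-rational varieties [Sm] are pseudo-rational. In characteristic zero, pseudo-rational is equivalent to having rational singularities. A model of such a variety over a finitely generated $\mathbb Z$-algebra has $F$-rational closed fibres over a dense open subset of the base [Har, MS].

**(K4)** Let $\operatorname{char}k>0$. If $k[\Delta]$ is Cohen–Macaulay, then $R$ is $F$-injective. A positively graded Cohen–Macaulay $F$-injective $k$-algebra with negative $a$-invariant and $F$-rational punctured spectrum is $F$-rational. The second statement is the Fedder–Watanabe criterion [FW]. For both in this form, see [CDV, proof of Corollary 3.4(iii)].

**(K5)** Give a finite poset the topology whose open sets are the up-sets, or the one whose open sets are the down-sets. Its sheaf cohomology with constant coefficients is the cohomology of its order complex. Its locally constant sheaves of sets correspond to covering spaces of the order complex. See [Qu, §1].

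### The degeneration

Finitely many inequalities in a term order can be realized by an integer weight. So we can choose $w\in\mathbb N^n$ that selects the leading terms of the reduced Gröbner basis of $I$ and satisfies
$$w_1/d_1<w_2/d_2<\dots<w_n/d_n.\tag{2.1}$$
Put $y_i=t^{w_i}x_i$, and let
$$A=k[t,y_1,\dots,y_n]\subset R[t^{\pm1}]$$
be the subalgebra generated by these elements. It is a domain, and by [Ei, §15.8],
$$A[t^{-1}]=R[t^{\pm1}],\qquad A/tA=k[\Delta],$$
where $k[\Delta]$ is now written in the variables $y_i$. Put
$$\mathcal U=\operatorname{Spec}A\setminus V(y_1,\dots,y_n).$$
A subscript $0$ will denote the closed subscheme $t=0$. Thus $\mathcal U_0$ is the punctured spectrum of $k[\Delta]$, and $\mathcal U\setminus\mathcal U_0=U\times\mathbb G_m$.

## 3. Normality of the total space and its derived form

**Lemma 3.1.** *If $U$ is normal, so is $\mathcal U$. If $U$ is Cohen–Macaulay, so is $\mathcal U$.*

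*Proof.* Suppose $U$ is normal. Let $\operatorname{Spec}B\subset\mathcal U$ be a nonempty affine open set, and let $g\in\operatorname{Frac}B$ be integral over $B$. Since $B[t^{-1}]$ is normal, $g=b/t^c$ with $b\in B$ and $c\ge0$ minimal. If $c>0$, an integral equation for $g$ shows that a power of $b$ lies in $tB$. As $B/tB$ is reduced, $b\in tB$, contradicting minimality. So $g\in B$.

Suppose $U$ is Cohen–Macaulay. Then $H^i_{\mathfrak m}(R)$ has finite length for $i<\dim R$. By (K1) the same holds for $k[\Delta]$, so $\mathcal U_0$ is Cohen–Macaulay by local duality. Hence $\mathcal U$ is Cohen–Macaulay along the Cartier divisor $\mathcal U_0$. It is also Cohen–Macaulay on $U\times\mathbb G_m$. ∎

Call a proper birational morphism of varieties $f:Y\to Z$ *split* if $\mathcal O_Z\to Rf_*\mathcal O_Y$ has a left inverse in the derived category. The next lemma is standard; compare [Ko] and [MMRS, §3].

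**Lemma 3.2.** *Let $f:Y\to Z$ be a proper birational morphism of varieties, with $Z$ Cohen–Macaulay of dimension $e$. Let $\mathcal C$ be the cokernel of the trace $f_*\omega_Y\to\omega_Z$.*

1. *The morphism $f$ is split if and only if $\mathcal C=0$. If $Z$ is pseudo-rational, then $f$ is split.*
2. *If $z\in Z$ is a closed point with local ring $(B,\mathfrak n)$, the Matlis dual of $\mathcal C_z$ is the kernel of $H^e_{\mathfrak n}(B)\to H^e_{f^{-1}(z)}(Y,\mathcal O_Y)$.*

*Proof.* The Grothendieck dual of $\mathcal O_Z\to Rf_*\mathcal O_Y$ is a map
$$\tau:Rf_*\omega_Y^\bullet\to\omega_Z[e].$$
Its source lives in degrees $\ge-e$, and $\mathcal H^{-e}(\tau)$ is the trace. Local duality gives (2).

The trace is injective, since $\omega_Y$ is torsion-free and $f$ is birational. If $\mathcal C=0$, then
$$\omega_Z[e]\cong f_*\omega_Y[e]\to Rf_*\omega_Y^\bullet$$
is a right inverse of $\tau$. Dualizing shows that $f$ is split. Conversely, a splitting gives a right inverse of $\tau$, so $\mathcal C=0$.

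If $Z$ is pseudo-rational, the composite of $f$ with the normalization of $Y$ is split by what we have just shown. Hence $f$ is split. ∎

Lemma 3.1 extends normality across a reduced divisor. The next proposition extends splitting across an $F$-injective divisor. Its Frobenius computation is the one used by Fedder and Watanabe [FW].

**Proposition 3.3.** *Let $\operatorname{char}k=p>0$. Let $Z$ be a Cohen–Macaulay variety, and let $t$ be a nonzero regular function on $Z$ such that $Z_0=V(t)$ is $F$-injective. Let $f:Y\to Z$ be a proper birational morphism of varieties that is split over $Z\setminus Z_0$. Then $f$ is split. Moreover, for every open $\Omega\subset Z_0$ and every $j$, the map*
$$H^j(\Omega,\mathcal O_{Z_0})\to H^j(f^{-1}\Omega,\mathcal O_{Y_0})$$
*is injective.*

*Proof.* Use the notation of Lemma 3.2. The coherent sheaf $\mathcal C$ is supported on $Z_0$, so it is killed by some power $t^c$. Fix a closed point $z\in Z_0$, and let $N\subset H^e_{\mathfrak n}(B)$ be the kernel in Lemma 3.2(2). Then $t^cN=0$. Also $N$ is stable under the Frobenius action $\mathrm{Fr}$, because absolute Frobenius commutes with $f$.

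Since $B$ is Cohen–Macaulay, the connecting map
$$\partial:H^{e-1}_{\mathfrak n}(B/tB)\to H^e_{\mathfrak n}(B)$$
is injective. Its image is the submodule killed by $t$. For $q=p^a$, the maps $t^{q-1}\mathrm{Fr}^a$, $\mathrm{Fr}^a$, $\mathrm{Fr}^a$ form an endomorphism of the exact sequence
$$0\to B\xrightarrow{\,t\,}B\to B/tB\to0 .$$
Therefore $t^{q-1}\mathrm{Fr}^a\circ\partial=\partial\circ\mathrm{Fr}^a$.

Suppose $N\neq0$. Then $N$ contains a nonzero element killed by $t$, which has the form $\partial\eta$. For $q>c$ we get
$$\partial(\mathrm{Fr}^a\eta)=t^{q-1}\mathrm{Fr}^a(\partial\eta)\in t^{q-1}N=0 .$$
Thus $\mathrm{Fr}^a\eta=0$, contradicting $F$-injectivity. So $\mathcal C=0$ and $f$ is split.

Since $t$ is a nonzerodivisor on both $Z$ and $Y$, the projection formula gives
$$Rf_*\mathcal O_Y\otimes^L\mathcal O_{Z_0}=Rf_*\mathcal O_{Y_0}.$$
So $\mathcal O_{Z_0}\to Rf_*\mathcal O_{Y_0}$ has a left inverse in the derived category of $Z$. Now take hypercohomology over an open subset of $Z$ that meets $Z_0$ in $\Omega$. ∎

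## 4. The tropical modification

This section makes no assumption on the singularities of $U$.

Let $V=\operatorname{Spec}R\cap\mathbb G_m^n$. No variable lies in $I$, so $V$ is dense in $\operatorname{Spec}R$. Let $\operatorname{Trop}V\subset\mathbb R^n$ be the set of vectors $(\operatorname{val}x_1,\dots,\operatorname{val}x_n)$ arising from points of $V$ over real-valued extensions of the trivially valued field $k$.

By the Bieri–Groves theorem, $\operatorname{Trop}V$ is a nonempty finite union of rational polyhedral cones [Gu, §3]. It is invariant under translation by $\mathbb Rd$, where $d=(d_1,\dots,d_n)$, because $I$ is homogeneous. In the coordinates $(y,t)$, the tropical variety of $V\times\mathbb G_m$ is
$$\mathcal T=\{(v,\lambda)\in\mathbb R^n\times\mathbb R:\ v-\lambda w\in\operatorname{Trop}V\}.$$

The variety $\mathcal U$ is the closure of $V\times\mathbb G_m$ in the toric variety $(\mathbb A^n\setminus0)\times\mathbb A^1$ with coordinates $(y,t)$. The fan of this toric variety has support $\Theta\times\mathbb R_{\ge0}$, where
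$$\Theta=\{v\in\mathbb R^n:\ \min_iv_i=0\}.$$
Cut this fan by finitely many rational hyperplanes to obtain a subdivision $\Sigma$ in which $\mathcal T\cap|\Sigma|$ is a union of cones. Let $\mathcal Y$ be the reduced closure of $V\times\mathbb G_m$ in the toric variety of $\Sigma$. The subdivision induces a proper birational morphism of varieties
$$\pi:\mathcal Y\to\mathcal U .$$

The locus $t\ne0$ corresponds to the cones in the hyperplane $\lambda=0$. The coordinate change $y_i=t^{w_i}x_i$ fixes this hyperplane pointwise. Hence
$$\pi|_{t\ne0}=\pi'\times\mathrm{id}:\ Y\times\mathbb G_m\to U\times\mathbb G_m\tag{4.1}$$
for a proper birational morphism of varieties $\pi':Y\to U$.

### Two finite spaces

Let $P$ be the poset of nonempty faces of $\Delta$, with the up-sets as open sets. The smallest open set containing a face $G$ is $\mathrm{St}(G)=\{F\in P:F\supset G\}$. Define
$$\alpha:\mathcal U_0\to P,\qquad \alpha(z)=\{i:y_i(z)\ne0\}.$$
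This map is continuous, since $\alpha^{-1}\mathrm{St}(G)=\operatorname{Spec}k[\Delta][y_G^{-1}]$, where $y_G=\prod_{i\in G}y_i$.

Let $Q$ be the poset of cones of $\Sigma$ that are contained in $\mathcal T$ but not in $\{\lambda=0\}$, with the down-sets as open sets. Slicing at $\lambda=1$ identifies $Q$ with the poset of cells of a polyhedral complex with support
$$C=\Theta\cap(w+\operatorname{Trop}V).$$
For $\sigma\in Q$ put $\varphi(\sigma)=\{i:v_i=0\text{ on }\sigma\}$. For $z\in\mathcal Y_0$, let $\beta(z)$ be the cone whose torus orbit contains $z$.

**Lemma 4.1.** *These formulas define continuous maps $\beta:\mathcal Y_0\to Q$ and $\varphi:Q\to P$, and $\alpha\circ\pi=\varphi\circ\beta$ on $\mathcal Y_0$.*

*Proof.* Let $z\in\mathcal Y_0$ and $\sigma=\beta(z)$. Choose a discrete valuation of $k(\mathcal Y)$ dominating $\mathcal O_{\mathcal Y,z}$. It gives a point $(v,\lambda)\in\mathcal T$ with $\lambda>0$. The characters in $\sigma^\vee$ are regular at $z$, and those that are units there are exactly the ones in $\sigma^\perp$. So $(v,\lambda)$ lies in the relative interior of $\sigma$. By the choice of $\Sigma$, it follows that $\sigma\in Q$.

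Now let $\sigma\in Q$, and take $(v,1)$ in its relative interior. This point of $\mathcal T$ comes from a homomorphism from $A$ to a valuation ring, with $\operatorname{val}y_i=v_i$ and $\operatorname{val}t=1$. Its reduction is a point of $\operatorname{Spec}k[\Delta]$ whose nonzero coordinates are indexed by $\varphi(\sigma)$. So $\varphi(\sigma)\in\Delta$. This face is nonempty because $v\in\Theta$.

The preimage under $\beta$ of $\{\tau\in Q:\tau\subset\sigma\}$ is the intersection of $\mathcal Y_0$ with the affine toric chart of $\sigma$. So $\beta$ is continuous. The map $\varphi$ reverses inclusions, so it is continuous. Finally, $y_i$ is nonzero on the orbit of $\sigma$ exactly when $i\in\varphi(\sigma)$, which gives the identity. ∎

For $1\le m\le n$ define open sets
$$P_m=\{F\in P:F\cap[m]\ne\emptyset\},\qquad Q_m=\varphi^{-1}P_m,\qquad \Omega_m=\alpha^{-1}P_m .$$
Lemma 4.1 gives a commutative square
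$$\begin{array}{ccc}\pi^{-1}\Omega_m&\xrightarrow{\ \beta\ }&Q_m\\ {\scriptstyle\pi}\downarrow&&\downarrow{\scriptstyle\varphi}\\ \Omega_m&\xrightarrow{\ \alpha\ }&P_m .\end{array}\tag{4.2}$$
The map $F\mapsto F\cap[m]$ is an order-preserving retraction of $P_m$ onto the face poset of $\Delta_m$, and $F\cap[m]\subset F$. So the order complex of $P_m$ is homotopy equivalent to $\Delta_m$.

**Lemma 4.2.** *The order complex of $Q_m$ is contractible.*

*Proof.* The cells in $Q_m$ form a polyhedral complex with support
$$C_m=\{v\in C:\ v_i=0\text{ for some }i\le m\}.$$
Cover $C_m$ by its maximal closed cells. Cover the order complex of $Q_m$ by the order complexes of the face posets of these cells. The two covers have the same nerve, and all nonempty intersections in both are contractible. By the nerve theorem [Bj, Theorem 10.6], it suffices to contract $C_m$.

Define $\rho:\mathbb R^n\to\Theta$ by $\rho(u)=u-(\min_iu_i/d_i)\,d$. For $v\in C_m$ and $0\le s\le1$, put
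$$h_s(v)=\rho\big((1-s)v+sw\big).$$
We have $(1-s)v+sw=w+(1-s)(v-w)$. Since $\operatorname{Trop}V$ is a cone invariant under $\mathbb Rd$, it follows that $h_s(v)\in C$.

Choose $i\le m$ with $v_i=0$. For every $j>m$, (2.1) gives
$$\frac{(1-s)v_i+sw_i}{d_i}=\frac{sw_i}{d_i}\le\frac{(1-s)v_j+sw_j}{d_j}.$$
So the minimum in the definition of $\rho$ is attained at an index in $[m]$, and $h_s(v)\in C_m$. Finally, $h_0$ is the identity and $h_1$ is constant with value $\rho(w)$. This point lies in $C_1\subset C_m$, so $C_m$ is nonempty and contractible. ∎

## 5. Proofs of Theorems A and B and Corollary C

**Proof of Theorem B(1).** By Lemma 3.1, $\mathcal U$ is normal. By Zariski's connectedness theorem, the proper surjection $\pi$ has connected fibres.

Put $\psi=\alpha\circ\pi:\pi^{-1}\Omega_m\to P_m$, and let $G\in P_m$. The scheme $\operatorname{Spec}k[\Delta][y_G^{-1}]$ is nonempty and connected, because each of its irreducible components contains the torus orbit with support $G$. Since $\pi$ is closed with connected fibres, $\psi^{-1}\mathrm{St}(G)$ is also nonempty and connected.

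Let $\mathcal L$ be a locally constant sheaf of sets on $P_m$. It is constant on each $\mathrm{St}(G)$. By the previous paragraph, the map
$$\mathcal L\to\psi_*\psi^{-1}\mathcal L$$
is an isomorphism. In particular, $\psi_*$ takes constant sheaves to constant sheaves.

By Lemma 4.2 and (K5), $\varphi^{-1}\mathcal L$ is constant. By (4.2), so is $\psi^{-1}\mathcal L=\beta^{-1}\varphi^{-1}\mathcal L$. Hence $\mathcal L$ is constant. Thus every locally constant sheaf on $P_m$ is constant, and (K5) shows that $\Delta_m$ is connected and simply connected. ∎

**Proof of Theorem B(2).**

*Step 1: acyclicity in characteristic $p$.* By Lemma 3.1, $\mathcal U$ is Cohen–Macaulay. Stanley–Reisner rings are $F$-pure, so $\mathcal U_0$ is $F$-injective. The morphism $\pi'$ in (4.1) is split by Lemma 3.2. By flat base change, $\pi$ is split over $t\ne0$. Proposition 3.3 therefore shows that
$$H^j(\Omega_m,\mathcal O_{\mathcal U_0})\to H^j(\pi^{-1}\Omega_m,\mathcal O_{\mathcal Y_0})\tag{5.1}$$
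is injective.

Cover $P_m$ by the sets $\mathrm{St}(\{i\})$ for $i\le m$. The alternating Čech complex of the constant sheaf $k$ for this cover is the simplicial cochain complex of $\Delta_m$.

The preimages of these sets form an affine cover of $\Omega_m$. So $H^*(\Omega_m,\mathcal O_{\mathcal U_0})$ is computed by the complex with terms
$$\bigoplus_{G\subset[m],\ |G|=j+1}k[\Delta][y_G^{-1}].$$
This complex is $\mathbb Z^n$-graded. Pullback of constants identifies the cochain complex of $\Delta_m$ with its part of degree $0$, which is a direct summand. By naturality of the map from Čech cohomology to sheaf cohomology, the composite
$$H^j(\Delta_m;k)\to H^j(P_m,k)\xrightarrow{\alpha^*}H^j(\Omega_m,\mathcal O_{\mathcal U_0})\tag{5.2}$$
is injective.

By (4.2), the composite of the injections (5.2) and (5.1) factors through $H^j(Q_m,k)$. By Lemma 4.2 and (K5), this group is $0$ for $j>0$ and $k$ for $j=0$. Hence $\Delta_m$ is acyclic over $k$.

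*Step 2: acyclicity in characteristic zero.* We first check that $R$ is geometrically integral. By part (1), $\Delta$ is connected. So $H^1_{\mathfrak m}(R)_0=0$ by (K1) and (K2), and the degree zero part of $H^0(U_{\bar k},\mathcal O)$ is $\bar k$. Idempotents have degree zero, so $U_{\bar k}$ is connected. It is also normal, hence integral. It is dense in the reduced scheme $\operatorname{Spec}R_{\bar k}$, which is therefore integral.

Choose a finitely generated $\mathbb Z$-algebra $\Lambda\subset k$ containing the coefficients of the reduced Gröbner basis of $I$. This basis is monic. By Buchberger's criterion, it remains a Gröbner basis with the same leading terms modulo every maximal ideal of $\Lambda$.

At a general closed point of $\operatorname{Spec}\Lambda$, the resulting ideal is prime, because geometric integrality spreads out. Its punctured spectrum is $F$-rational, hence pseudo-rational, by (K3). Step 1 shows that $\Delta_m$ is acyclic over a finite field. By universal coefficients it is acyclic over $\mathbb Q$, and hence over $k$.

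*Step 3: the rings.* For $i<\dim R$, the module $H^i_{\mathfrak m}(k[\Delta])$ has finite length, as in Lemma 3.1. By (K2) it is then concentrated in multidegree $0$, so it equals $\widetilde H^{i-1}(\Delta;k)=0$. For $i=\dim R$, (K2) and acyclicity show that it vanishes in all degrees $\ge0$. So $k[\Delta]$ is Cohen–Macaulay with negative $a$-invariant. By (K1), so is $R$. ∎

**Proof of Theorem B(3).** By (K3), part (2) applies. Now apply (K4). ∎

**Proof of Theorem A.** For the standard grading, $U$ is a $\mathbb G_m$-bundle over $X$. So $U$ is regular, hence pseudo-rational, and it is $F$-rational in positive characteristic. Apply Theorem B and the identity $H^j(X,\mathcal O_X)=H^{j+1}_{\mathfrak m}(R)_0$ for $j>0$. ∎

**Proof of Corollary C.** For $m\ge2$, let $L_m$ be the link of $m$ in $\Delta_m$. Then $\Delta_m$ is obtained from $\Delta_{m-1}$ by attaching the cone over $L_m$. By Theorem B(2) and Mayer–Vietoris, $L_m$ is nonempty and acyclic. It has dimension at most one, so it is a tree, possibly a single vertex.

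Collapse $L_m$ to a vertex $i$. Joining each of these collapses with $m$, and then removing the pair $\{m\}\subset\{i,m\}$, collapses $\Delta_m$ onto $\Delta_{m-1}$. By induction $\Delta$ collapses to the point $\Delta_1$. ∎

## 6. Finite torsors

In this section $k$ is algebraically closed, the grading is standard, and $X$ is normal. We use the first step of Hironaka's argument as it appears in [Ca]: the parameter $t$ is a uniformizer at each generic point of the special fibre. For related valuations attached to Gröbner degenerations, see [KM].

Fix a total group order on $\mathbb Z^n$ that first compares the weights $w\cdot a$, and extend it to $\mathbb Q^n$. Valuations in this section are written with the convention $\nu(g+h)\le\max(\nu(g),\nu(h))$ and $\nu(0)=-\infty$.

Let $M$ be the set of $a\in\mathbb N^n$ whose support is a face of $\Delta$. Let $M_\ell$ be its subset of total degree $\ell$. The monomials $x^a$ with $a\in M$ form a basis of $R$. For $g\in R$, let $\operatorname{lm}(g)$ be the largest exponent in the expansion of $g$ in this basis, with $\operatorname{lm}(0)=-\infty$.

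**Lemma 6.1.** *There are valuations $\nu_F:(\operatorname{Frac}R)^\times\to\mathbb Z^n$, trivial on $k$ and indexed by the facets $F$ of $\Delta$, such that $\operatorname{lm}(g)=\max_F\nu_F(g)$ for all $g\in R$.*

*Proof.* Let $\mathfrak p=(t,\ y_j:j\notin F)\subset A$. It is a minimal prime of $tA$. Since $A/tA$ is reduced, $A_{\mathfrak p}$ is a discrete valuation ring with uniformizer $t$. Its residue field is $k(y_i:i\in F)$.

For nonzero $g\in\operatorname{Frac}R$, let $c(g)$ be the integer for which $t^{c(g)}g$ is a unit of $A_{\mathfrak p}$. Let $\bar g$ be the residue of this unit. Grade $A\subset R[t^{\pm1}]$ by powers of $t$, so that $y_i$ has weight $w_i$. The ideal $\mathfrak p$ is homogeneous, so $\bar g$ is a homogeneous rational function of weight $c(g)$.

Define $\nu_F(g)$ to be the largest exponent in a numerator of $\bar g$ minus the largest exponent in the corresponding denominator. Then $\nu_F(gh)=\nu_F(g)+\nu_F(h)$ and $w\cdot\nu_F(g)=c(g)$. The inequality for $g+h$ follows in three cases:

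- If $c(g)>c(h)$, then $g+h$ has the same residue as $g$.
- If $c(g)=c(h)$ and $\bar g+\bar h\ne0$, then the residue of $g+h$ is $\bar g+\bar h$.
- If $c(g)=c(h)$ and $\bar g+\bar h=0$, then $g+h=0$ or $c(g+h)<c(g)$.

Now let $0\ne g=\sum_{a\in M}\gamma_ax^a$, and let $c$ be the largest weight that occurs. Then $t^cg\in A$, and its image in $k[\Delta]$ is $\sum_{w\cdot a=c}\gamma_ay^a$. If some exponent in this sum is supported in $F$, then $\nu_F(g)$ is the largest such exponent. Otherwise $w\cdot\nu_F(g)<c$. Taking the maximum over $F$ gives $\operatorname{lm}(g)$. ∎

**Proposition 6.2.** *Let $E$ be a vector bundle of rank $r$ on $X$ with $\chi(E(\ell))=r\chi(\mathcal O_X(\ell))$ for all $\ell$. Suppose that, for some $b\ge1$, there are $r$ forms*
$$\theta_1,\dots,\theta_r\in H^0(X,\operatorname{Sym}^bE^\vee)$$
*whose only common zero in each fibre of $E$ is the origin. Then $E$ is trivial.*

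*Proof.* We first record an identity. Let $K\supset k(X)$ be a field with a valuation $\nu$ that is trivial on $k$, and let $O$ be its valuation ring. Since $X$ is proper, $\operatorname{Spec}K\to X$ extends to $\operatorname{Spec}O$. Let $s\in E\otimes K$ have coordinates $s_1,\dots,s_r$ in a basis of the free module $E\otimes O$. Then
$$\max_i\nu(\theta_i(s))=b\,\max_j\nu(s_j).\tag{6.1}$$
To see this for $s\neq0$, divide $s$ by a coordinate of largest value. The resulting vector has coordinates in $O$ and nonzero reduction. So all the $\theta_i$ take values in $O$ on it, and at least one of these values is a unit.

Choose $\ell$ so large that $H=H^0(X,E(\ell))$ has dimension $r|M_\ell|$ and $H^0(X,\mathcal O_X(b\ell))=R_{b\ell}$. For $s\in H$ we have $\theta_i(s)\in R_{b\ell}$, and these elements are not all zero if $s\neq0$. Define
$$\|s\|=\tfrac1b\max_i\operatorname{lm}(\theta_i(s)).$$

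The pullback of $\mathcal O_X(1)$ to $U$ is canonically trivial, so $s$ defines a vector in $E\otimes\operatorname{Frac}R$. Lemma 6.1 and (6.1) give
$$\|s\|=\max_F\max_j\nu_F(s_{F,j}),$$
where the $s_{F,j}$ are the coordinates of $s$ in a basis over the valuation ring of $\nu_F$. This formula shows that $\|s+s'\|\le\max(\|s\|,\|s'\|)$, and that $\|s\|\in\mathbb Z^n$ for $s\ne0$. Since $b\|s\|\in M_{b\ell}$, we conclude that $\|s\|\in M_\ell$.

Thus $H$ is filtered by the subspaces $H_{\le a}=\{s:\|s\|\le a\}$ for $a\in M_\ell$. Choose a complement $W_a$ of $H_{<a}$ in $H_{\le a}$. Every nonzero $s\in W_a$ has $\|s\|=a$. Hence the $r$ homogeneous polynomials on $W_a$ given by
$$s\longmapsto\text{the coefficient of }x^{ba}\text{ in }\theta_i(s),\qquad i=1,\dots,r,$$
have no common zero other than $0$. As $k$ is algebraically closed, $\dim W_a\le r$. But
$$\sum_{a\in M_\ell}\dim W_a=\dim H=r|M_\ell|,$$
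so every $W_a$ has dimension exactly $r$.

Take $a=(\ell,0,\dots,0)$, which is the smallest element of $M_\ell$ by (2.1). For nonzero $s\in W_a$ we have $\theta_i(s)=\gamma_ix_1^{b\ell}$, with constants $\gamma_i$ that are not all zero. So the rational section $s/x_1^\ell$ of $E$ satisfies $\theta_i(s/x_1^\ell)=\gamma_i$.

Apply (6.1) to the discrete valuation at each codimension one point of $X$. It shows that $s/x_1^\ell$ is regular there. Since $X$ is normal, this section is regular everywhere. It vanishes nowhere, because some $\gamma_i$ is nonzero. Hence $s\mapsto s/x_1^\ell$ defines a map $W_a\otimes\mathcal O_X\to E$ that is injective on every closed fibre. Both bundles have rank $r$, so it is an isomorphism. ∎

**Proof of Theorem D.** Let $f:T\to X$ be a torsor under a finite group scheme $\Gamma$ of order $r$. The bundle $E=f_*\mathcal O_T$ is associated with the regular representation $W$ of $\Gamma$, and $f^*E$ is trivial. We check the hypotheses of Proposition 6.2.

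The map $f$ is finite and flat of degree $r$, so $f_*f^*$ is multiplication by $r$ on Chow groups. It follows that the Chern classes of $E$ of positive degree act as zero on the rational Chow groups of $X$. The Riemann–Roch theorem for complete schemes [Fu, Corollary 18.3.1] then gives $\chi(E(\ell))=r\chi(\mathcal O_X(\ell))$.

The polynomial ring $k[W]$ is finite over its graded subring of invariants [Mu, §12]. By graded Noether normalization, there are $r$ homogeneous invariants of positive degree whose only common zero is the origin. After taking powers, they have the same degree $b$. They descend to the required forms $\theta_i$ on $E$.

So $E$ is trivial. Put $B=H^0(T,\mathcal O_T)$. The algebra map $B\otimes\mathcal O_X\to f_*\mathcal O_T$ is then an isomorphism, so $T\cong\operatorname{Spec}B\times X$ over $X$. Since $\operatorname{Spec}B$ has a $k$-point, the torsor has a section and is trivial.

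The last two assertions follow by taking $\Gamma$ to be a constant group, or $\Gamma=\mu_N$. ∎

## 7. Remarks

**The hypotheses are needed.** Use the lexicographic order with $x_1<\dots<x_n$.

- The nodal cubic $x_1x_2x_3+x_1^3+x_2^3$ from [CDV] has initial complex a circle. So normality cannot be dropped from Theorem B(1).
- In characteristic different from $2$, the quartic surface $x_1x_2x_3x_4+x_1^4+x_2^4+x_3^4$ has a single singular point, so it is normal and Cohen–Macaulay. Its initial complex is a $2$-sphere. So these two properties do not suffice in Theorem B(2).

**Contractibility.** Suppose $\Delta$ is the initial complex of a nonsingular projective variety in every positive characteristic. By Theorem B it is simply connected and acyclic over every $\mathbb F_p$, hence contractible. I do not know whether occurring over a single field forces contractibility when $\dim X\ge3$.
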